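\documentclass{siamltex}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tail}[1]{\left\langle #1\right\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newtheorem{remark}{Remark}[section]

\title{Asymptotic behaviour of fully nonlinear elliptic equations with random coefficients and random Dirichlet data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Dirichlet problem for a uniformly elliptic, positively homogeneous, fully nonlinear equation whose coefficients and boundary datum are both random and oscillate on the same small scale. Under a mixing condition of arbitrary polynomial order, we prove that the boundary layer has a deterministic tail and that the problem homogenizes in every bounded $C^1$ domain. The rate is algebraic when the domain is smooth and the coefficients have a finite range of dependence. Neither convexity nor a restriction on the ellipticity ratio is needed. This settles the Dirichlet case of a problem raised by Feldman, Kim and Souganidis. The main tool is a random damping of the boundary layer. Finally, we show that homogenization can fail if mixing is replaced by ergodicity.
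\end{abstract}

\section{Introduction}

The purpose of this article is to determine how a rapidly varying random boundary datum is felt inside a random medium. Let $D\subset\R^d$, $d\geq2$, be a bounded $C^1$ domain with inner unit normal $n(x)$. We consider
\be\label{eq:main}
\left\{\begin{array}{ll}
F\left(D^2u^\e,x/\e,\omega\right)=0&\text{in }D,\\[1mm]
u^\e(x)=g\left(x,x/\e,\omega\right)&\text{on }\p D,
\end{array}\right.
\ee
where $\omega$ belongs to a probability space $(\Omega,\bP)$ and will usually be omitted. The model case is an Isaacs equation. Then $u^\e$ is the value of a game in which two opponents control the covariance of a diffusion, and $g$ is paid at the exit point. The datum oscillates with an amplitude of order one, so that a boundary layer forms along $\p D$. The problem is to decide whether $u^\e$ has a limit outside this layer as $\e\to0$.

Let $\cM^\pm$ be the Pucci extremal operators with ellipticity constants $1$ and $\Lambda$. Throughout the paper we assume, for some $C_0\geq1$ and $\alpha\in(0,1]$, that
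\begin{gather}
\cM^-(M-N)\leq F(M,y)-F(N,y)\leq\cM^+(M-N),\qquad F(tM,y)=tF(M,y)\quad(t\geq0),\label{hyp:F}\\
|F(M,y)-F(M,y')|\leq C_0|M|\,|y-y'|,\label{hyp:Freg}\\
0\leq g\leq1,\qquad|g(x,y)-g(x',y')|\leq C_0\left(|x-x'|+|y-y'|\right)^\alpha.\label{hyp:g}
\end{gather}
Here $x,x'\in\p D$, $y,y'\in\R^d$, and $M,N$ are symmetric matrices. Any bounded datum can be normalized to take values in $[0,1]$. Solutions are understood in the viscosity sense, and the comparison principle holds under \eqref{hyp:F}--\eqref{hyp:Freg} (see \cite{IL}).

\subsection{General results on homogenization and boundary layers}

When the datum does not oscillate, the limit is known. We shall use the following two theorems.
\begin{itemize}
\item[\bf(I1)] (Caffarelli, Souganidis and Wang \cite{CSW}.) Let $F$ be stationary and ergodic. There is a deterministic operator $\bar F=\bar F(M)$ satisfying \eqref{hyp:F} such that, almost surely, every locally uniform limit as $\e\to0$ of solutions of $F(D^2u,x/\e)=0$ in an open set solves $\bar F(D^2u)=0$ there.
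\item[\bf(I2)] (Armstrong and Smart \cite{AS}.) Assume moreover that $F$ has a finite range of dependence. Let $w^\e$ and $\bar w$ solve these two equations in a smooth bounded domain, with the same deterministic Lipschitz datum. Then
$$\bP\left(\|w^\e-\bar w\|_\infty\geq\e^{\gamma_0}\right)\leq C\exp(-1/\e),\qquad0<\e\leq1.$$
Here $\gamma_0>0$ and $C$ depend only on the structural constants and the range of dependence and, in the case of $C$, on the domain and the Lipschitz norm of the datum.
\end{itemize}

Oscillating data have mostly been studied in periodic media. We refer to G\'erard-Varet and Masmoudi \cite{GVM} and to Armstrong, Kuusi, Mourrat and Prange \cite{AKMP} for linear systems in divergence form, and to Barles and Mironescu \cite{BM}, Feldman \cite{Feldman}, and Feldman and Kim \cite{FK} for fully nonlinear equations. For random linear equations in divergence form, boundary layer correctors are estimated by Bella, Fischer, Josien and Raithel in \cite{BFJR}.

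The closest work to ours is that of Feldman, Kim and Souganidis \cite{FKS}. They homogenize \eqref{eq:main}, with a rate, when $g$ is strongly mixing and the operator $F=F(M)$ is \emph{deterministic and independent of $y$}. In addition, $F$ must be convex or concave, or else its ellipticity ratio must be restricted. They remove this restriction only in a half-space, for checkerboard data satisfying a logarithmic Sobolev inequality. They state as an open problem the case where both the operator and the datum are random.

Let us explain the difficulty. The value of the solution at distance $r$ from the wall, in units of $\e$, depends on about $r^{d-1}$ cells of the boundary. Each cell can change it by $O(r^{-\beta})$, where $\beta>0$ is very small if $\Lambda$ is large. The usual concentration inequalities then bound the variance by $r^{d-1-2\beta}$, which does not tend to zero.

\subsection{Definition of the limit problem}

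We take for $\Omega$ the space of realizations of $(F,g)$, on which $\R^d$ acts by translations $\tau_y$ of the fast variable. For $E\subset\R^d$, let $\cG(E)$ be the $\sigma$-algebra generated by all $F(M,y)$ and $g(x,y)$ with $y\in E$. Let $b(E_1,E_2)$ be the coefficient of absolute regularity between $\cG(E_1)$ and $\cG(E_2)$, that is, the total variation distance between their joint law and the product of the marginals. Our hypotheses are the following.
\begin{itemize}
\item[\bf(H1)] The measure $\bP$ is invariant under the translations $\tau_y$, $y\in\R^d$.
\item[\bf(H2)] There is $\theta>0$ such that, if $E_1,E_2$ lie in a ball of radius $R$ and $\dist(E_1,E_2)\geq r\geq1$, then
$$b(E_1,E_2)\leq C_0\,(R/r)^{C_0}\,r^{-\theta}.$$
\end{itemize}
No independence between $F$ and $g$ is required. Hypothesis {\bf(H2)} implies ergodicity. It follows from $\phi$-mixing at any polynomial rate, and it holds for every $\theta$ if $(F,g)$ has a finite range of dependence.

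For $x\in\p D$ and a unit vector $n$, the boundary layer profile $V=V_{x,n}$ is the unique bounded solution of
\be\label{eq:BL}
F(D^2V,y)=0\quad\text{in }\{y\cdot n>0\},\qquad V(y)=g(x,y)\quad\text{on }\{y\cdot n=0\}.
\ee

\begin{theorem}\label{thm:tail}
Assume {\bf(H1)-(H2)}. There is a deterministic continuous function $G$ such that, for all $x$ and $n$,
$$V_{x,n}(rn)\to G(x,n)\quad\text{almost surely as }r\to\infty.$$
If $F$ has a finite range of dependence, then $G$ is H\"older continuous and $\bE|V_{x,n}(rn)-G(x,n)|\leq Cr^{-\gamma}$ for some $C,\gamma>0$ independent of $x,n,r$.
\end{theorem}

We set $\bar g(x):=G(x,n(x))$, and we define $\bar u\in\mathcal C(\overline D)$ by
\be\label{eq:lim}
\bar F(D^2\bar u)=0\quad\text{in }D,\qquad\bar u=\bar g\quad\text{on }\p D.
\ee

\subsection{Convergence result}~

\begin{theorem}\label{thm:conv}
Assume {\bf(H1)-(H2)}, and let $u^\e$ solve \eqref{eq:main}.
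\begin{enumerate}
\item As $\e\to0$, $u^\e\to\bar u$ locally uniformly in $D$, in probability.
\item If $\theta\geq20d$, the convergence is almost sure.
\item If $D$ is smooth and $F$ has a finite range of dependence, there are $C,\gamma>0$ such that
$$\bP\Big(\sup_{\dist(x,\p D)\geq\e^\gamma}|u^\e(x)-\bar u(x)|>\e^\gamma\Big)\leq C\e^\gamma.$$
\end{enumerate}
\end{theorem}

\begin{remark}
All three conclusions hold if $D$ is smooth and $(F,g)$ has a finite range of dependence. For a deterministic operator, the theorem removes the convexity and ellipticity restrictions of \cite{FKS}. We do not try to optimize $\gamma$ or the bound on the probability, and we do not treat the Neumann problem, which is also considered in \cite{FKS}.
\end{remark}

\subsection{Behaviour at the limit without mixing}

Since {\bf(I1)} requires only ergodicity, it is natural to ask whether {\bf(H2)} can be dropped. For the boundary layer, the answer depends on convexity. Let $\cE_n$ be the conditional expectation with respect to the events invariant under all $\tau_y$ with $y\cdot n=0$.

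\begin{definition}[Non-resonant direction]
The unit vector $n$ is said to be {\bf non-resonant} if $\cE_n=\bE$.
\end{definition}

\begin{proposition}\label{prop:convex}
Assume {\bf(H1)}, and that the action of $\R^d$ is ergodic. Suppose that $F(M,y)\geq\tr(aM)$ for a constant positive definite matrix $a$; this holds if $F=F(M)$ is convex. Then $\cE_n[V(rn)]$ is nondecreasing in $r$, and $V(rn)$ converges in $L^1(\Omega)$ towards $\lim_{r\to\infty}\cE_n[V(rn)]$. This limit is deterministic if $n$ is non-resonant, which is the case for all but countably many $n$.
\end{proposition}

\begin{theorem}\label{thm:counter}
Let $d=3$ and
\be\label{def:Isaacs}
F(M)=\tr M+\max(M_{11},0)+\min(M_{22},0).
\ee
There is a stationary ergodic Lipschitz field $g=g(y)\in[0,1]$ for which $e_3$ is non-resonant, and yet the profile with normal $e_3$ is such that $V(re_3)$ does not converge in law as $r\to\infty$. If $D$ coincides with $\{x_3>0\}$ near the origin, then $u^\e(te_3)$ does not converge in law for any small $t>0$.
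\end{theorem}

\subsection{Strategy of proof of Theorem \ref{thm:conv}}

Our argument has a formal resemblance to Dalibard's treatment of Ekman layers driven by a random wind \cite{Dalibard}. There, the profile is sought as a stationary random field. Since it cannot be estimated directly, a damping factor $e^{-\delta s}$ is inserted in front of the datum. The damped profiles are estimated, and the damping is removed at the end. The effective boundary term is obtained by an ergodic filtering, as it is in Proposition \ref{prop:convex}.

The layer equation in \cite{Dalibard} is linear and has an explicit kernel, so its estimates do not apply here. We use a random damping. The datum is cut into blocks, and each block is multiplied by an independent Bernoulli variable of mean $e^{-\delta}$. Let $Z_\delta\in[0,1]$ be the value of the damped profile at a given point, and let $\iota$ be the largest change that one block can produce. We shall see that
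\be\label{eq:idea}
\int_0^\infty\Var(Z_\delta)\,d\delta\leq\iota.
\ee
The number of blocks does not appear in this bound, which is why any exponent $\beta>0$ is sufficient. For small $\delta$ the erased blocks are sparse, and ellipticity shows that $Z_\delta$ is close to $Z_0$.

Inequality \eqref{eq:idea} combines the Efron--Stein inequality with the Margulis--Russo formula (see \cite{BLM}). Its use is in the spirit of Russo's approximate zero-one law \cite{Russo} and of sprinkling in percolation theory \cite{Grimmett}. It controls the fluctuations at one scale. We reach all larger scales by a multiscale induction of the kind used for Anderson localization \cite{DK}. The alternating construction in Theorem \ref{thm:counter} is inspired by Ziliotto's example for Hamilton--Jacobi equations \cite{Ziliotto}.

Section \ref{sec:BL} contains the deterministic estimates. The fluctuations at one scale are studied in Section \ref{sec:one}. Theorems \ref{thm:tail} and \ref{thm:conv} are proved in Section \ref{sec:conv}, and the results without mixing in Section \ref{sec:erg}.

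\section{Construction of the boundary layer terms}\label{sec:BL}

We work in the fast variable. The letter $U$ denotes either a half-space, with datum $g(x,\cdot)$ for a fixed $x$, or the domain $D/\e$, with datum $y\mapsto g(\e y,y)$. For $y\in U$ we set $\varrho(y):=\dist(y,\p U)$. There is $\rho_U$ such that, for every $z\in\p U$ with inner normal $\nu$ and every $t\leq\rho_U$, the ball $B(z-t\nu,t/4)$ does not meet $U$. We can take $\rho_U=\infty$ for a half-space and $\rho_U=\rho_D/\e$ for $D/\e$, and we assume $\e\leq\rho_D$.

Constants $C$ may depend on $D$ and on the constants in the hypotheses, but not on $\e$, $x$, $n$, or the parameters $K,r$ used below. The parameter $K$ is always larger than such a constant.

\subsection{Continuity estimates}

By a \emph{subsolution} we mean a continuous viscosity solution of $\cM^+(D^2w)\geq0$. By comparison, the difference of two solutions of $F=0$, or of $\bar F=0$, is a subsolution. Constants solve both equations. The positive part of a subsolution can be extended by zero across any portion of the boundary where it vanishes, and it remains a subsolution.

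The following form of the Krylov--Safonov growth lemma is proved in Appendix A.

\begin{lemma}\label{lem:growth}
Let $P$ be a point of $\p U$ or, if $U$ is a half-space, an affine subspace of $\p U$ of dimension $d-2$. Let $0\leq s<\rho\leq\rho_U$. Let $w$ be a subsolution in $\{s<\dist(\cdot,P)<\rho\}$, with values in $[0,1]$, which vanishes outside $U$. Then, for some $\beta=\beta(d,\Lambda)\in(0,1)$,
$$w(y)\leq C\max\left(\frac{s}{\dist(y,P)},\frac{\dist(y,P)}{\rho}\right)^\beta.$$
\end{lemma}

In particular, let $z\in\p U$ and $\rho\leq\rho_U$. If $u,u'$ are solutions in $U\cap B(z,\rho)$ with values in $[0,1]$, and $|u-u'|\leq\eta$ on $\p U\cap B(z,\rho)$, then
\be\label{est:loc}
|u-u'|(y)\leq\eta+C\left(|y-z|/\rho\right)^\beta.
\ee
Taking $\rho=\infty$ in the lemma gives the maximum principle for bounded subsolutions in a half-space. Hence \eqref{eq:BL} has a unique bounded solution, which is constructed by exhaustion and takes values in $[0,1]$. By uniqueness, it is stationary along the wall:
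\be\label{eq:stat}
V(y+z,\omega)=V(y,\tau_z\omega)\quad\text{if }z\cdot n=0.
\ee

A \emph{local solution in a ball $B$} is a continuous function $u:\overline U\cap B\to[0,1]$ which solves $F(D^2u,y)=0$ in $U\cap B$ and equals the datum on $\p U\cap B$. After decreasing $\beta$, in particular so that $\beta\leq\alpha$, local solutions satisfy
\begin{eqnarray}
|u(y')-u(y)|&\leq&C\left(|y'-y|/\varrho(y)\right)^\beta\quad\text{if }B(y,\varrho(y))\subset B,\label{est:int}\\
|u(y)-u(z)|&\leq&C|y-z|^\beta\quad\text{if }z\in\p U,\ B(z,1)\subset B.\label{est:bd}
\end{eqnarray}
The first bound is the interior H\"older estimate \cite{CC}. The second is \eqref{est:loc} with $u'\equiv u(z)$ and $\rho=|y-z|^{1/2}$.

\begin{lemma}\label{lem:stab}
Let $U,U'$ be two domains as above, $z\in\p U\cap\p U'$, $2\leq\rho\leq\rho_U$ and $\kappa\leq1$. Assume that each point of either boundary in $B(z,\rho)$ lies within distance $\kappa$ of a point of the other boundary, and that the data at these two points differ by at most $C\kappa^\alpha$. If $u,u'$ are corresponding local solutions in $B(z,2\rho)$, then
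$$|u-u'|(y)\leq C\kappa^\beta+C\left(|y-z|/\rho\right)^\beta\quad\text{in }U\cap U'\cap B(z,\rho).$$
\end{lemma}

\begin{proof}
By \eqref{est:bd}, $|u-u'|\leq C\kappa^\beta$ on $\p(U\cap U')\cap B(z,\rho)$. Apply Lemma \ref{lem:growth} to $(\pm(u-u')-C\kappa^\beta)_+$, extended by zero outside $U\cap U'$.
\end{proof}

\subsection{Localized profiles}

For $y\in U$ and $K\varrho(y)\leq\rho_U$, we define
$$u_K^+(y):=\sup\left\{u(y),\ u\text{ a local solution in }B(y,K\varrho(y))\right\},$$
and $u_K^-(y)$ as the corresponding infimum. The solution in the whole of $U$ lies between these two numbers. By \eqref{est:loc}, centered at a point of $\p U$ nearest to $y$,
\be\label{est:env}
0\leq u_K^+(y)-u_K^-(y)\leq CK^{-\beta}.
\ee
By \eqref{est:int}, \eqref{est:bd} and the stability of viscosity solutions, $u_K^\pm(y)$ are semicontinuous functions of the restriction of $(F,g)$ to the ball, for locally uniform convergence. They are therefore measurable with respect to $\cG(B(y,K\varrho(y)))$.

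\section{The fluctuations at one scale}\label{sec:one}

In this section we assume {\bf(H1)-(H2)} and prove the following result.

\begin{proposition}\label{prop:one}
The quantity
$$\sigma(r):=\sup_{x,n}\bE\left|V_{x,n}(rn)-\bE V_{x,n}(rn)\right|$$
tends to zero as $r\to\infty$. If $F$ has a finite range of dependence, then $\sigma(r)\leq Cr^{-\gamma}$ for some $\gamma>0$.
\end{proposition}

We choose coordinates so that $n=e_d$. We fix $K$ and $r\geq1$, and we set
$$\ell:=K^{-(d+2)/\beta}\,r,\qquad h:=K^{-2}\ell.$$
The length $\ell$ will be the size of the blocks. The datum will be read on the plane $\Pi:=\{y_d=h\}$.

\subsection{Reduction to the homogenized operator}

Let $\cO$ be a smooth domain with $B_1^+\subset\cO\subset B_2^+$, where $B_t^+:=B(0,t)\cap\{y_d>0\}$. Given $\rho\geq1$, a rotation $S$ and a $\rho^{-1}$-Lipschitz function $\varphi:\R^d\to[0,1]$, let $w$ and $\bar w$ solve $F=0$ and $\bar F=0$ in $\rho S\cO$, with datum $\varphi$. Set
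$$e(\rho):=\sup_S\bE\Big[\sup_\varphi\|w-\bar w\|_\infty\Big].$$
The next lemma is deduced from {\bf(I1)-(I2)} in Appendix B.

\begin{lemma}\label{lem:e}
We have $e(\rho)\to0$ as $\rho\to\infty$. If $F$ has a finite range of dependence, then $e(\rho)\leq C\rho^{-\gamma}$ for some $\gamma>0$.
\end{lemma}

Let $(y_i)_{i\in I}$ be the nodes of a cubic grid of mesh $h/K$ in $\Pi$ which lie within distance $3Kr$ of $he_d$. Let $\chi_i$ be the associated multilinear hat functions. For $a\in[0,1]^I$, let $W_a$ be the bounded solution of
$$\bar F(D^2W_a)=0\quad\text{in }\{y_d>h\},\qquad W_a=\sum_{i\in I}a_i\chi_i\quad\text{on }\Pi,$$
and set $f(a):=W_a(re_d)$. The function $f$ is deterministic, continuous, nondecreasing in each variable, and takes values in $[0,1]$. We shall evaluate it at the random vector
$$\psi_i:=u_K^+(y_i),\qquad i\in I,$$
where the localized profile refers to $U=\{y_d>0\}$. Notice that $\psi_i$ depends only on the medium in $B(y_i,Kh)$.

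\begin{lemma}\label{lem:red}
We have $\bE|V(re_d)-f(\psi)|\leq CK^{-\beta}+K^Ce(Kr)$.
\end{lemma}

\begin{proof}
Let $\varphi:=\sum\psi_i\chi_i$, extended independently of $y_d$. By \eqref{est:env} and \eqref{est:int}, $|\varphi-V|\leq CK^{-\beta}$ on $\Pi\cap B(he_d,Kr)$. Let $w$ and $\bar w$ solve $F=0$ and $\bar F=0$ in $he_d+Kr\cO$, with datum $\varphi$. Estimate \eqref{est:loc} in the half-space $\{y_d>h\}$ gives
$$|V-w|(re_d)+|\bar w-W_\psi|(re_d)\leq CK^{-\beta}.$$
The Lipschitz constant of $\varphi$ is at most $CK/h\leq K^C/(Kr)$. By homogeneity and stationarity, $\bE\|w-\bar w\|_\infty\leq K^Ce(Kr)$.
\end{proof}

We now check that $f$ is insensitive to changes of the datum on thin sets.

\begin{lemma}\label{lem:thin}
Let $a,a'\in[0,1]^I$.
\begin{enumerate}
\item If $W_a=W_{a'}$ on $\Pi$ outside a ball of radius $d\ell$ centered on $\Pi$, then $|f(a)-f(a')|\leq CK^{-d-2}$.
\item Let $0<s\leq d\ell$. Let $(P_k)$ be a family of points of $\Pi$, or of parallel affine subspaces of $\Pi$ of dimension $d-2$, at mutual distances at least $Ks/(3d)$. If $W_a=W_{a'}$ on $\Pi$ outside the $s$-neighbourhood of $\bigcup P_k$, then $|f(a)-f(a')|\leq CK^{-\beta/3}$.
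\end{enumerate}
\end{lemma}

\begin{proof}
We apply Lemma \ref{lem:growth} in $\{y_d>h\}$ to $w=(W_a-W_{a'})_+$, and then exchange $a$ and $a'$. In the first case, the lemma with $\rho=\infty$ gives $w(re_d)\leq C(\ell/r)^\beta=CK^{-d-2}$.

In the second case, let $z\in\Pi$ and $y=z+K^{1/3}s\,e_d$. If $\dist(z,P_k)\leq K^{2/3}s$ for some $k$, we use the lemma around $P_k$, with radii $s$ and $Ks/(6d)$. Otherwise we use it around $z$, with radii $0$ and $K^{2/3}s/2$. In both cases $w(y)\leq CK^{-\beta/3}$. By the maximum principle, this bound holds in the whole half-space $\{y_d\geq h+K^{1/3}s\}$, which contains $re_d$.
\end{proof}

\subsection{The damped profiles}

The following lemma is the precise form of \eqref{eq:idea}.

\begin{lemma}\label{lem:damp}
Let $Y_1,\dots,Y_N$ be independent random vectors with entries in $[0,1]$. Let $\Phi$ be a measurable function of $N$ such vectors, with values in $[0,1]$. Assume that replacing any one of its arguments by zero decreases $\Phi$ by an amount lying in $[0,\iota]$. For $\delta\geq0$, let $\zeta_1,\dots,\zeta_N$ be independent Bernoulli variables of mean $e^{-\delta}$, independent of the $Y_k$, and set
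$$Z_\delta:=\Phi(\zeta_1Y_1,\dots,\zeta_NY_N).$$
Then $\int_0^\infty\Var(Z_\delta)\,d\delta\leq\iota$.
\end{lemma}

\begin{proof}
Let $Z_\delta^k$ be obtained by replacing the $k$-th argument by zero. It does not depend on $(\zeta_k,Y_k)$. The Efron--Stein inequality \cite[Theorem 3.1]{BLM} therefore yields
$$\Var(Z_\delta)\leq\sum_k\bE\left[(Z_\delta-Z_\delta^k)^2\right]\leq\iota\sum_k\bE\left[Z_\delta-Z_\delta^k\right].$$
If the means $p_k=\bE\zeta_k$ are treated as separate variables, then $\bE Z_\delta$ is affine in $p_k$, and equals $\bE Z_\delta^k$ at $p_k=0$. Thus $p_k\,\p_{p_k}\bE Z_\delta=\bE[Z_\delta-Z_\delta^k]$. With $p_k=e^{-\delta}$ for all $k$, we obtain
$$\Var(Z_\delta)\leq-\iota\,\frac{d}{d\delta}\bE Z_\delta.$$
It remains to integrate, using $0\leq Z_\delta\leq1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:one}}~

\noindent{\it $\bullet$ First step. Independent blocks.}

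The subspaces $\Pi\cap\{y_m\in\ell\Z\}$, $1\leq m\leq d-1$, cut $\Pi$ into cubes of side $\ell$, which we call blocks. The number $N$ of blocks containing nodes is at most $K^{J-1}$, for an integer $J=J(d,\beta)$.

Let $\psi'$ be obtained from $\psi$ by setting $\psi_i'=0$ at all nodes within distance $2Kh$ of these subspaces. We perform this change for one value of $m$ at a time, and use the second part of Lemma \ref{lem:thin} with $s=3Kh=3\ell/K$. This gives
\be\label{est:corr}
|f(\psi)-f(\psi')|\leq CK^{-\beta/3}.
\ee
Write $f(\psi')=\Phi(\tilde Y_1,\dots,\tilde Y_N)$, where $\tilde Y_k$ collects the remaining values $\psi_i$ in the $k$-th block. These vectors depend on regions at mutual distances at least $2Kh$, contained in a ball of radius $4Kr$. We apply {\bf(H2)} to detach the blocks one after the other. It follows that the law of $(\tilde Y_k)_k$ is within total variation distance
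\be\label{est:TV}
CN(r/h)^{C_0}(Kh)^{-\theta}\leq K^Cr^{-\theta}
\ee
of the law of independent vectors $(Y_k)_k$ with the same marginals. (If $Kh<1$, this bound is trivial.)

\vskip2mm
\noindent{\it $\bullet$ Second step. Choice of the damping.}

By monotonicity and the first part of Lemma \ref{lem:thin}, Lemma \ref{lem:damp} applies with $\iota=CK^{-d-2}$. Hence there exists $\delta\in[0,K^{-d}]$ such that
\be\label{est:var}
\Var(Z_\delta)\leq CK^{-2}.
\ee

\vskip2mm
\noindent{\it $\bullet$ Third step. Removal of the damping.}

We say that the $k$-th block is erased if $\zeta_k=0$, which has probability at most $K^{-d}$. We say that two blocks are neighbours if their centers are within distance $K\ell$. A block has at most $CK^{d-1}$ neighbours. The probability that some block has $J$ or more erased neighbours is therefore at most
$$N\left(CK^{d-1}K^{-d}\right)^J\leq C/K.$$
Outside this event, a greedy colouring splits the erased blocks into at most $J$ classes, none of which contains two neighbours. We erase the classes one at a time, and apply the second part of Lemma \ref{lem:thin} with $s=d\ell$, the $P_k$ being the centers. We infer that
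\be\label{est:remove}
\bE|Z_0-Z_\delta|\leq CJK^{-\beta/3}+C/K\leq CK^{-\beta/3}.
\ee

We now gather Lemma \ref{lem:red} and \eqref{est:corr}--\eqref{est:remove}. Since $\bE|X-\bE X|\leq2\bE|X-c|$ for every constant $c$, we get
$$\sigma(r)\leq CK^{-\beta/3}+K^C\left(r^{-\theta}+e(Kr)\right).$$
By Lemma \ref{lem:e}, letting $r\to\infty$ and then $K\to\infty$ proves the first assertion. For the second, we take for $K$ a small power of $r$. $\square$

\section{Proof of convergence}\label{sec:conv}

Proposition \ref{prop:one} does not prevent $\bE V(rn)$ from drifting as $r$ grows. Moreover, it concerns a flat wall. Both issues are settled by the induction of the next paragraph, which does not use stationarity.

\subsection{From one scale to all larger scales}

We set
$$q:=40d,\qquad A:=\max(4,2q/\theta).$$
Given $K_0$ and $r_0\geq K_0^A$, we define
$$K_{j+1}:=K_j^{1+2/A},\qquad r_{j+1}:=K_j^2r_j.$$
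Then $K_{j+1}\leq K_j^{3/2}$ and $r_j/r_0=(K_j/K_0)^A$. In particular, $r_j\geq K_j^A$.

\begin{proposition}\label{prop:multi}
Assume {\bf(H2)}, and let $K_0$ be large enough. Let $B_*$ be a ball of radius at most $\rho_U$, or the whole space if $U$ is a half-space. Let $c\geq0$, and assume that
$$\bP\left(u^+_{K_0}(y)>c\right)\leq K_0^{-q}\quad\text{whenever }\varrho(y)=r_0,\ B(y,K_0r_0)\subset B_*.$$
Then, for all $j\geq1$,
$$\bP\left(u^+_{K_j}(y)>c+CK_0^{-\beta/2}\right)\leq K_j^{-q}\quad\text{whenever }r_j\leq\varrho(y)\leq r_{j+1},\ B(y,K_j\varrho(y))\subset B_*.$$
The symmetric statement holds for lower bounds on $u^-$.
\end{proposition}

\begin{proof}
We prove the estimate by induction, with thresholds $c_0=c$ and $c_j=c_{j-1}+CK_{j-1}^{-\beta/2}$. This is sufficient, because $\sum_jK_j^{-\beta/2}\leq2K_0^{-\beta/2}$ for large $K_0$.

Let $y$ be as in the statement, and write $K=K_{j-1}$, $r=r_{j-1}$, $r'=\varrho(y)$. Then $K^2r\leq r'\leq K^5r$. Consider the set
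$$\Sigma:=\{y'\in U,\ \varrho(y')=r\}\cap B(y,Kr'/2).$$
It has an $(r/K)$-net $(y_i)\subset\Sigma$ with at most $CK^{7d}$ points. Each ball $B(y_i,Kr)$ lies in $B(y,K_jr')\subset B_*$. We call $y_i$ \emph{bad} if $u_K^+(y_i)>c_{j-1}$. By induction, this has probability at most $K^{-q}$.

If $|y_i-y_k|\geq4Kr$, then by {\bf(H2)} both points are bad with probability at most $K^{-2q}+Cr^{-\theta}\leq CK^{-2q}$. Hence the probability that there is such a pair of bad points is at most
$$CK^{14d-2q}\leq K^{-3q/2}\leq K_j^{-q}.$$

Suppose that there is no such pair, and let $u$ be a local solution in $B(y,K_jr')$. If bad points exist, let $z_*\in\p U$ be nearest to one of them, and set $H:=\overline{B(z_*,5Kr)}$. Otherwise, set $H:=\emptyset$. By \eqref{est:int},
$$u\leq\tilde c:=c_{j-1}+CK^{-\beta}\quad\text{on }\Sigma\setminus H.$$
Let $w$ be equal to $(u-\tilde c)_+$ in $\{\varrho>r\}$ and to zero elsewhere. Then $w$ is a subsolution in $B(y,Kr'/2)\setminus H$.

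If $H\neq\emptyset$ and $|y-z_*|\leq\sqrt K\,r'$, we apply Lemma \ref{lem:growth} around $z_*$, with radii $5Kr$ and $Kr'/4$; notice that $|y-z_*|\geq r'\geq K^2r$. In the remaining cases, we apply it around a point of $\p U$ nearest to $y$, with radii $0$ and $\sqrt K\,r'/2$. Each time we find $w(y)\leq CK^{-\beta/2}$. Thus $u^+_{K_j}(y)\leq c_j$, which closes the induction.

The lower bounds follow upon replacing $u$, $F(M,y)$, $g$ by $1-u$, $-F(-M,y)$, $1-g$.
\end{proof}

\subsection{The tail of the boundary layer}

We prove Theorem \ref{thm:tail}. For each large $K$, Proposition \ref{prop:one} provides $r_0=r_0(K)\geq K^A$ such that $\sigma(r_0)\leq K^{-q-1}$. If $F$ has a finite range of dependence, we take for $r_0(K)$ a fixed power of $K$. Set $G_K(x,n):=\bE V_{x,n}(r_0n)$. By Markov's inequality,
\be\label{est:seed}
\bP\left(|V_{x,n}(r_0n)-G_K(x,n)|>1/K\right)\leq K^{-q}.
\ee
By \eqref{eq:stat} and \eqref{est:env}, Proposition \ref{prop:multi} applies in the half-space, with $K_0=K$ and $c=G_K\pm CK^{-\beta}$. Therefore
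\be\label{est:half}
\bP\left(|V(rn)-G_K|>CK^{-\beta/2}\right)\leq2K_j^{-q}\quad\text{for }r_j\leq r\leq r_{j+1},\ j\geq1.
\ee
The interval $[r_j,r_{j+1}]$ has an $(r_j/K_j)$-net of at most $K_j^3$ points. The Borel--Cantelli lemma and \eqref{est:int} then show that
$$\limsup_{r\to\infty}|V(rn)-G_K|\leq CK^{-\beta/2}\quad\text{almost surely.}$$
Since $K$ is arbitrary, $V(rn)$ converges almost surely to a deterministic number $G(x,n)$, and
\be\label{est:GK}
|G(x,n)-G_K(x,n)|\leq CK^{-\beta/2}.
\ee

Next, let $|x-x'|+|n-n'|\leq2/(K^2r_0)$. Lemma \ref{lem:stab}, with $z=0$, $\rho=Kr_0/4$ and $\kappa=C/K$, together with \eqref{est:int}, gives $|V_{x,n}(r_0n)-V_{x',n'}(r_0n')|\leq CK^{-\beta}$. Hence
\be\label{est:cont}
|G(x,n)-G(x',n')|\leq CK^{-\beta/2}\quad\text{if }|x-x'|+|n-n'|\leq\frac{2}{K^2r_0(K)}.
\ee
Thus $G$ is continuous. When $r_0(K)$ is a power of $K$, \eqref{est:cont} is a H\"older estimate, and \eqref{est:half}--\eqref{est:GK} give the algebraic rate. $\square$

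\subsection{The bounded domain}

We now prove Theorem \ref{thm:conv}. Let $\tilde u^\e$ be the solution of
$$F(D^2\tilde u^\e,x/\e)=0\quad\text{in }D,\qquad\tilde u^\e=\bar g\quad\text{on }\p D.$$
This family is equicontinuous in $\overline D$, by \eqref{est:loc} and the interior H\"older estimate. By {\bf(I1)}, it converges uniformly to $\bar u$, almost surely. It remains to compare $u^\e$ and $\tilde u^\e$.

\vskip2mm
\noindent{\it $\bullet$ First step. The initial scale.}

Fix $K_0=K$ and $r_0=r_0(K)$. Choose $\tau=\tau(K)>0$ such that $2\tau\leq\rho_D$, the boundary is a graph in the balls of radius $4\tau$ centered on $\p D$, and
$$|x-x_0|+|n(x)-n(x_0)|\leq\frac1{K^2r_0}\quad\text{for }x,x_0\in\p D,\ |x-x_0|\leq4\tau.$$
If $D$ is smooth, we take $\tau=1/(CK^2r_0)$. We assume that $\e$ is so small that $K_1r_1\leq\tau/\e$, and we set $U=D/\e$.

Let $x_0\in\p D$ and $B_*=B(x_0/\e,2\tau/\e)$. Let $\varrho(y)=r_0$ and $B(y,Kr_0)\subset B_*$. We write $y=z+r_0n(\e z)$, where $z\in\p U$ is nearest to $y$. In $B(z,Kr_0)$, the boundary of $U$ is within distance $C/K$ of the hyperplane through $z$ with normal $n(x_0)$. By Lemma \ref{lem:stab}, with $\rho=Kr_0/4$, and by \eqref{est:int},
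$$\left|u_K^\pm(y)-V_{x_0,n(x_0)}\left(r_0n(x_0),\tau_z\omega\right)\right|\leq CK^{-\beta}.$$
In view of {\bf(H1)}, \eqref{est:seed} and \eqref{est:GK}, the hypothesis of Proposition \ref{prop:multi} holds in $B_*$, with $c=\bar g(x_0)\pm CK^{-\beta/2}$.

\vskip2mm
\noindent{\it $\bullet$ Second step. The final scale.}

Let $j\geq1$ be the largest index such that $K_jr_j\leq\tau/\e$. Then
\be\label{est:last}
\tau/\e\leq K_{j+1}r_{j+1}\leq K_j^4r_j\leq K_j^{A+4}r_0.
\ee
Let $\varrho(y)=r_j$, and let $x_0/\e$ be a point of $\p U$ nearest to $y$. The ball $B(y,K_jr_j)$ is contained in the corresponding ball $B_*$. Proposition \ref{prop:multi} gives
$$\bP\left(|u^\e(\e y)-\bar g(x_0)|>CK^{-\beta/2}\right)\leq2K_j^{-q}.$$
On the other hand, $|\e y-x_0|\leq\tau/K$. Hence \eqref{est:cont} and \eqref{est:loc} give the deterministic bound $|\tilde u^\e(\e y)-\bar g(x_0)|\leq CK^{-\beta/2}$.

We use these estimates on an $(r_j/K_j)$-net of $\{\varrho=r_j\}$. By \eqref{est:last}, such a net needs at most $C(K_j/(\e r_j))^d\leq C\tau^{-d}K_j^{5d}$ points. The interior H\"older estimate extends the bound on $u^\e-\tilde u^\e$ to the whole level set. The comparison principle extends it to $\{\varrho\geq r_j\}$. Since $5d-q\leq-q/2$ and $\e r_j\leq\tau$, we deduce from \eqref{est:last} that
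\be\label{est:final}
\bP\Big(\sup_{\dist(x,\p D)\geq\tau}|u^\e-\tilde u^\e|>CK^{-\beta/2}\Big)\leq C\tau^{-d}\left(\frac{\e r_0}{\tau}\right)^{q/(2A+8)}.
\ee

\vskip2mm
\noindent{\it $\bullet$ Third step. Conclusion.}

Letting $\e\to0$ and then $K\to\infty$ in \eqref{est:final}, with $\tau(K)\to0$, proves the first assertion.

If $\theta\geq20d$, then $A=4$ and the exponent in \eqref{est:final} is at least $5$. By the Borel--Cantelli lemma, the convergence is almost sure along $\e_k=k^{-1/2}$. Let $\e_{k+1}\leq\e\leq\e_k$. For $x\in\p D$, the points $x/\e$ and $x/\e_k$ are at distance at most $C\e_k$, and the data there differ by at most $C\e_k^\alpha$. By \eqref{est:bd} and comparison,
$$|u^\e(\e y)-u^{\e_k}(\e_ky)|\leq C\e_k^\beta\quad\text{for }y\in(D/\e)\cap(D/\e_k).$$
This proves the second assertion.

Under the hypotheses of the third assertion, $r_0$ and $1/\tau$ are bounded by powers of $K$. We choose $K=\e^{-s}$, with $s>0$ so small that $K_1r_1\leq\tau/\e$ and that the right-hand side of \eqref{est:final} is bounded by a positive power of $\e$. Moreover, $\bar g$ is H\"older continuous. Up to a uniform error bounded by a positive power of $\e$, it can thus be replaced by a function with Lipschitz norm at most $C\e^{-\gamma_0/2}$. By comparison, homogeneity and {\bf(I2)}, $\|\tilde u^\e-\bar u\|_\infty$ is bounded by a positive power of $\e$, outside an event of probability $C\exp(-1/\e)$. Taking $\gamma$ small completes the proof. $\square$

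\section{Behaviour at the limit without mixing}\label{sec:erg}

\subsection{Proof of Proposition \ref{prop:convex}}

The profile satisfies $\tr(aD^2V)\leq0$. It therefore lies above the Poisson integral of its trace on $\{y\cdot n=t\}$. By \eqref{eq:stat}, this reads
\be\label{eq:poisson}
V(rn,\omega)\geq\int_{n^\perp}p(z)\,V\left(tn,\tau_{(r-t)z}\omega\right)dz,\qquad r>t>0,
\ee
where $p$ is a probability density depending only on $a$ and $n$. Set $Y_t:=\cE_n[V(tn)]$. Applying $\cE_n$ to \eqref{eq:poisson} gives $Y_r\geq Y_t$. Hence $Y_t$ has a limit $Y$ in $L^1(\Omega)$.

By the mean ergodic theorem, the right-hand side of \eqref{eq:poisson} tends to $Y_t$ in $L^2(\Omega)$ as $r\to\infty$. Consequently $\limsup_r\bE(Y-V(rn))_+\leq\bE(Y-Y_t)$ for all $t$, and this upper limit is zero. Since $\bE V(rn)=\bE Y_r\to\bE Y$, we obtain $V(rn)\to Y$ in $L^1(\Omega)$.

The last statement goes back to Pugh and Shub \cite{PS}. If $n'\neq\pm n$, the projections $\cE_n$ and $\cE_{n'}$ commute, and their product is $\bE$ because $n^\perp+n'^\perp=\R^d$. The ranges of $\cE_n-\bE$ and $\cE_{n'}-\bE$ are thus orthogonal. As $L^2(\Omega)$ is separable, only countably many of these ranges are nontrivial. $\square$

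\subsection{Proof of Theorem \ref{thm:counter}}

Let $F$ be given by \eqref{def:Isaacs}. For a continuous periodic function $a$ on $\R^2$, let $V[a]$ be the bounded solution in $\{y_3>0\}$ with datum $a$. Its oscillation on $\{y_3=t\}$ is $O(t^{-\beta})$, by periodicity and \eqref{est:int}. By the maximum principle, $V[a]$ converges uniformly to a constant $\tail a$ as $y_3\to\infty$.

The map $a\mapsto\tail a$ is monotone and positively homogeneous. It commutes with the addition of constants and is invariant under dilations. Moreover, if $u$ is a solution then so is $-u(y_2,y_1,y_3)$. Hence, for functions of one variable,
\be\label{eq:sym}
\tail{-\varphi(y_2)}=-\tail{\varphi(y_1)}.
\ee

\begin{lemma}\label{lem:sep}
Let $a,b,c$ be continuous and $\Z^2$-periodic, with $b\geq0$. As the integer $L$ tends to infinity,
$$\tail{c+b\,a(L\,\cdot)}\to\tail{c+b\tail a}.$$
\end{lemma}

\begin{proof}
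Let $z\in\R^2$. We freeze $b$ and $c$ at $z$, and apply \eqref{est:loc} with $\rho=L^{-1/4}$. Uniformly in $z$, we find
$$V[c+b\,a(L\,\cdot)](z,L^{-1/2})=c(z)+b(z)V[a](Lz,L^{1/2})+o(1)=c(z)+b(z)\tail a+o(1).$$
The function $V[c+b\tail a]$ has the same behaviour on the plane $\{y_3=L^{-1/2}\}$. We conclude by the maximum principle above this plane.
\end{proof}

\begin{lemma}\label{lem:sparse}
There is $c_*>0$ such that, for every $\eta>0$, one can find a $1$-periodic Lipschitz function $\varphi:\R\to[0,1]$ with $\tail{\varphi(y_1)}\geq c_*$, whose support has measure at most $\eta$ in $\R/\Z$.
\end{lemma}

\begin{proof}
Let $a=\cos(2\pi y_1)$. The function $V[a]$ does not depend on $y_2$, so that it solves $\Delta V+(\p_1^2V)_+=0$ and is superharmonic. The harmonic extension $e^{-2\pi y_3}a$ does not solve this equation. The difference $V[a]-e^{-2\pi y_3}a$ is therefore positive in $\{y_3>0\}$. By periodicity and the maximum principle, it is bounded below by a positive constant in $\{y_3\geq1\}$. Thus $m:=\tail a>0$.

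Let $N\geq1$. By repeated use of Lemma \ref{lem:sep} with $b=1$, there are integers $0<L_1<\dots<L_N$ such that
$$S_N(y_1):=\frac1N\sum_{k=1}^N\cos(2\pi L_ky_1)\quad\text{satisfies}\quad\tail{S_N}\geq m/2.$$
Set $\varphi:=(S_N-m/4)_+$, so that $\tail\varphi\geq m/4=:c_*$. Since $\int_0^1S_N^2=1/(2N)$, the support of $\varphi$ has measure at most $8/(m^2N)$.
\end{proof}

We now build the datum. Let $\varphi_k$ be given by Lemma \ref{lem:sparse} with $\eta=2^{-k}$. Starting from $g_0=0$ and $T_0=R_0=1$, we define $T_k\Z^2$-periodic functions with values in $[0,1]$ by
$$
g_k:=\left\{\begin{array}{ll}
\left(1-\varphi_k(y_1/T_k)\right)g_{k-1}+\varphi_k(y_1/T_k)&\text{if $k$ is odd},\\[1mm]
\left(1-\varphi_k(y_2/T_k)\right)g_{k-1}&\text{if $k$ is even}.
\end{array}\right.
$$
We set $m_k:=\tail{g_k}$. The period $T_k$ is a multiple of $T_{k-1}$, chosen so large that three conditions hold.
\begin{itemize}
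\item[(a)] $\|\varphi_k'\|_\infty\leq2^{-k}T_k$. This makes every $g_k$ $1$-Lipschitz.
\item[(b)] The $(kR_{k-1}/T_k)$-neighbourhood of the support of $\varphi_k$ has measure at most $2^{1-k}$ in $\R/\Z$.
\item[(c)] $m_k\geq m_{k-1}+c_*(1-m_{k-1})-1/k$ if $k$ is odd, and $m_k\leq(1-c_*)m_{k-1}+1/k$ if $k$ is even.
\end{itemize}
Condition (c) can be met thanks to Lemma \ref{lem:sep} and \eqref{eq:sym}. We then choose $R_k\geq R_{k-1}+1$ such that $|V[g_k]-m_k|\leq1/k$ in $\{y_3\geq R_k\}$. The sequence $(m_k)$ has no limit, since by (c) a limit would be equal to both $1$ and $0$.

Consider the projective limit of the tori $\R^2/T_k\Z^2$, with its Haar measure, and denote its elements by $(\omega_k)_k$. The image of $\R^2$ is dense in this compact group, so that horizontal translations act ergodically. By (b) and the Borel--Cantelli lemma, almost surely
$$g_k(\cdot+\omega_k)=g_{k-1}(\cdot+\omega_{k-1})\quad\text{in the disc of radius }kR_{k-1},\text{ for all large }k.$$
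Hence $g(y):=\lim_kg_k((y_1,y_2)+\omega_k)$ exists. It is a stationary ergodic $1$-Lipschitz field, for which $e_3$ is non-resonant. For large $k$, it coincides with $g_k(\cdot+\omega_k)$ in the disc of radius $kR_k$. By \eqref{est:loc}, almost surely,
$$|V(R_ke_3)-m_k|\leq1/k+Ck^{-\beta}\quad\text{for all large }k.$$
Therefore $V(re_3)$ does not converge in law.

Finally, if $D$ coincides with $\{x_3>0\}$ near the origin, then \eqref{est:loc} gives $|u^\e(te_3)-V(te_3/\e)|\leq Ct^\beta$, uniformly in $\e$. If $2Ct^\beta<\limsup m_k-\liminf m_k$, then $u^\e(te_3)$ does not converge in law along $\e=t/R_k$. $\square$

\section*{Appendix A: proof of Lemma \ref{lem:growth}}

Let $t=\dist(y,P)$, with $2s<t<\rho/2$. Assume that $w\leq m$ in the region $\mathcal A=\{t/2<\dist(\cdot,P)<2t\}$. Let $z$ be the projection of $y$ on $P$, and let $\nu$ be the inner normal at $z$. The function $m-w$ is nonnegative and satisfies $\cM^-(D^2(m-w))\leq0$ in $\mathcal A$. It is equal to $m$ in $B(z-t\nu,t/4)$.

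The points $z-t\nu$ and $y$ are joined by a circular arc of length at most $\pi t$, on which $\dist(\cdot,P)=t$. We cover this arc by a bounded number of overlapping balls of radius $t/C$, and apply the weak Harnack inequality \cite[Theorem 4.8]{CC} in each of them. This gives $m-w(y)\geq\kappa m$, with $\kappa=\kappa(d,\Lambda)\in(0,1/2)$.

By induction, $w\leq(1-\kappa)^k$ in $\{2^ks<\dist(\cdot,P)<2^{-k}\rho\}$. This is the announced estimate, with $2^{-\beta}=1-\kappa$.

\section*{Appendix B: proof of Lemma \ref{lem:e}}

We rescale by $\rho$, so that the domain is $S\cO$ and the datum is $1$-Lipschitz. Fix a realization for which {\bf(I1)} holds. Let $\rho_k\to\infty$, and let $S_k,\varphi_k$ be arbitrary. Along a subsequence, $S_k\to S$ and $\varphi_k\to\varphi$ locally uniformly. The solutions $w_k,\bar w_k$ are uniformly H\"older continuous up to the boundary. Every limit point of either sequence solves $\bar F=0$ in $S\cO$ with datum $\varphi$. By uniqueness, $\|w_k-\bar w_k\|_\infty\to0$. Thus $\sup_{S,\varphi}\|w-\bar w\|_\infty\to0$ almost surely, and $e(\rho)\to0$ by dominated convergence.

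Assume now that $F$ has a finite range of dependence. The hypotheses and the constants in {\bf(I2)} are unchanged if the medium is rotated, so we may take $S=\mathrm{Id}$. The set of $1$-Lipschitz functions from $B(0,2)$ to $[0,1]$ has a $\rho^{-1/(2d)}$-net, in the uniform norm, with at most $\exp(C\rho^{1/2})$ elements. We apply {\bf(I2)}, with $\e=1/\rho$, to each of these elements. By the comparison principle,
$$e(\rho)\leq\rho^{-\gamma_0}+2\rho^{-1/(2d)}+C\exp\left(C\rho^{1/2}-\rho\right).$$

\end{document}
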